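# Polishchuk's conjecture for all twisted forms, and the characters of Kazhdan–Laumon representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kazhdan and Laumon proposed to construct representations of a finite Chevalley group from twisted forms of a category glued from perverse sheaves on $G/U$. We prove, for every twist and with no monodromy assumption, that a power of $\prod_{i=1}^{2\ell(w_0)}(1-v^{2i})$ carries the Grothendieck group into the span of the objects of finite projective dimension. The bound $2\ell(w_0)$ is optimal for simple groups of rank at least two. We then show that the resulting representations are finite-dimensional and compute all their characters.

## 1. Introduction

Let $G$ be a split, semisimple, simply connected group over $\mathbb F_q$, with Borel subgroup $TU$ and Weyl group $(W,S)$. Put $r=|S|$, $N=\ell(w_0)$ and $X=G/U$. Let $d_1,\dots,d_r$ be the degrees of $W$. For $J\subset S$, let $L_J\subset P_J$ be the standard Levi and parabolic subgroups.

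Kazhdan and Laumon [KL] glued $|W|$ copies of $\operatorname{Perv}(X)$ into an abelian category $\mathcal A$. For $w\in W$ put $(\sigma A)_y=\mathrm{Fr}^*A_{yw}$. The twisted form $\mathcal A_{w,\mathbb F_q}$ is the category of pairs $(A,\phi_A:\sigma A\xrightarrow{\sim}A)$. Its Grothendieck group is a $\mathbb Z[v^{\pm1}]$-module, with $v$ acting by the Tate twist $(-\frac12)$. Let $K^{\rm fp}$ be the span of the pairs for which $A$ has finite projective dimension in $\mathcal A$. For such $A$ put
$$\chi(A,B)=\sum_i(-1)^i\operatorname{tr}\bigl(h\mapsto\sigma^{-1}(\phi_B^{-1}h\phi_A)\ \big|\ \operatorname{Ext}^i_{\mathcal A}(A,B)\bigr).$$
The Kazhdan–Laumon pairing is $\chi(A,\mathbb DB)$. Provided it extends to $K_0(\mathcal A_{w,\mathbb F_q})\otimes_{v\mapsto\sqrt q}\mathbb C$, the quotient by its kernel is the *Kazhdan–Laumon representation* $V_w$. It is a representation of $G(\mathbb F_q)\times T(w)$, where $T(w)=\{t\in T:\mathrm{Fr}(t)=w(t)\}$. Write $V_{w,\theta}$ for its isotypic parts under $T(w)$.

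### Previous results

- Kazhdan and Laumon conjectured that $\mathcal A$ has finite cohomological dimension. Bezrukavnikov and Polishchuk disproved this [P, Appendix].
- Polishchuk [P] proposed instead that $K^{\rm fp}$ generates a suitable localization of $K_0$, for $\mathcal A$ and its twisted forms. He proved this for $w=1$ in types $A_1,A_2,A_3,B_2$.
- Morton-Ferguson treated $w=1$ in all types [MF, Theorem 1.4]. For general $w$ he treated the monodromic subcategories $\mathcal A^{\mathcal L}_{w,\mathbb F_q}$ [MF, Theorem 1.5]. He left the characters of the representations open.
- Braverman and Polishchuk [BP] computed the characters of a variant of $V_{w,\theta}$ for nonsingular $\theta$. Eteve [E] computed a cohomological substitute for $V_w$.

To my knowledge, the conjecture for the full category with $w\ne1$ was open, as were the finite-dimensionality and the character of $V_{w,\theta}$ in general.

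### New results

Put $\Delta=\prod_{i=1}^{2N}(1-v^{2i})$.

**Theorem A.**

(i) There is an integer $m$, depending only on the root system, such that for all $q$ and all $w\in W$,
$$\Delta^m K_0(\mathcal A_{w,\mathbb F_q})\subset K^{\rm fp}.$$
The same holds within each $\mathcal A^{\mathcal L}_{w,\mathbb F_q}$.

(ii) Let $G$ be simple of rank at least $2$. If $g(v)K_0(\mathcal A_{1,\mathbb F_q})\subset K^{\rm fp}$, then $g(v_0)=0$ whenever $v_0^2$ is a primitive $2N$-th root of unity.

Thus the range $i\le 2N$ cannot be shortened. In particular the product printed in [MF, Theorem 1.4], which stops at $i=N$, has to be extended. The qualitative statement there is unaffected. Our proofs do not use the theorems of [MF].

Call a coset $x=W_Jy$ *fixed* if $xw=x$. Then $ywy^{-1}\in W_J$, and $y$ identifies $T(w)$ with $T(ywy^{-1})$, the group of rational points of a maximal torus of $L_J$. An irreducible character is *generic* if it has a Whittaker model for some nondegenerate character. Let $\rho_{x,\theta}$ be the projection of the signed Deligne–Lusztig character
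$$(-1)^{\ell(w)}R^{L_J}_{T(ywy^{-1})}(\theta)$$
to the span of the generic irreducible characters.

**Theorem B.** For every $w$ the pairing extends uniquely, and $V_w$ is finite-dimensional. Let $d$ be the dimension of the fixed space of $w$ in the reflection representation. For every character $\theta$ of $T(w)$,
$$[V_{w,\theta}]=\sum_{x=W_Jy\ \mathrm{fixed}}(-1)^{d-|S\setminus J|}\operatorname{Ind}_{P_J(\mathbb F_q)}^{G(\mathbb F_q)}\rho_{x,\theta}.$$

**Corollary C.**

(a) If $w$ is elliptic, $V_{w,\theta}$ is the generic part of $(-1)^{\ell(w)}R^G_{T(w)}(\theta)$. In particular $V_{w,1}$ is the Steinberg representation.

(b) An irreducible cuspidal representation occurs in some $V_w$ if and only if it is generic. In particular no cuspidal unipotent representation occurs.

### Method

We embed a quotient of the twisted Grothendieck group into the Grothendieck group of ordinary Weil sheaves on a reductive group, by taking Whittaker coefficients. Identities there can be checked on finite groups. The kernel is controlled by the full twist.

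The use of the full twist is due to Polishchuk, and the division into two parts is modelled on [MF]. The behaviour of Whittaker sheaves under Fourier transform goes back to Kazhdan; see [E], and [Ga] for $D$-modules. The complex in §7 was suggested by [KS].

## 2. Glued categories

We fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ and use it to define real weights. We write $D(Y)$ for the bounded constructible category over $\overline{\mathbb F}_q$, and $t_{\mathcal F}$ for the trace function of a Weil complex. A *constituent* of a complex is a simple subquotient of its perverse cohomology. Convolution always means $!$-convolution, and $(\ ,\ )$ is the standard Hermitian product of functions.

We use the following facts.

**(W1)** Simple Weil perverse sheaves are pure [Laf, VII.8]. The class of a Weil complex is determined by its trace functions over all finite extensions [Lau, 1.1.2].

**(W2)** If $\mathcal P,\mathcal P'$ are perverse and pure of weight $0$, then $t_{\mathbb D\mathcal P}=\overline{t_{\mathcal P}}$. Over growing finite extensions, $\limsup|(t_{\mathcal P},t_{\mathcal P'})|$ equals the dimension of the geometric $\operatorname{Hom}(\mathcal P,\mathcal P')$ [Ka, §§1.7–1.8].

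One may restrict to mixed objects, as in [MF]. All our constructions preserve them.

### 2.1. The gluing data

For $s\in S$, the variety $X$ is the complement of the zero section in a rank two symplectic bundle over $G/[P_s,P_s]$. Let $j$ be the inclusion, and put $\Phi_s=j^*\,\mathrm{FT}\,j_!$. The Fourier transform is taken with respect to an additive character $\psi$ and normalized by $[2](1)$.

By [KL] and [P, §5], reduced words give right t-exact functors $\Phi_y$ of bounded amplitude. There are associative maps $\Phi_y\Phi_z\to\Phi_{yz}$, invertible when lengths add. The kernel of $\Phi_y$ is $G$-equivariant, and its restriction to each $\{p\}\times X$ is perverse. Put $\Phi_{z,y}=\Phi_{zy^{-1}}$. Artin's vanishing theorem gives:

$$\text{If }\mathcal P\text{ is perverse and extended by zero from an affine open set, every }\Phi_y\mathcal P\text{ is perverse.}\tag{2.1}$$

Let $H$ be a copy of $T$, and put $\tilde G=(G\times H)/Z(G)$, with the centre embedded antidiagonally. This reductive group has connected centre $H$. For $y\in W$ let it act on the $y$-th copy of $X$ by
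$$(g,h)\cdot_y g'U=gg'\,y(h)U.$$
The symplectic pairing between the copies $y$ and $sy$ is $\tilde G$-invariant. So the gluing data commute with convolution by $D(\tilde G)$.

Give $\tilde G$ the Frobenius $F$ equal to $\mathrm{Fr}$ on $G$ and to $w^{-1}\mathrm{Fr}$ on $H$. This is compatible with $\sigma$. The group $\Gamma=\tilde G^F$ contains $G(\mathbb F_q)$ and $H^F=T(w)$, and we use these to define the actions on $V_w$.

### 2.2. Facets

A *facet* of type $I$ is a coset $f=W_Iy$. The facets $x\subset f$ index the relatively open cones $|x|$ of the Coxeter fan of $y^{-1}W_Iy$, in a real vector space $\mathfrak a_f$ of dimension $|I|$. Elements of $f$ are the chambers, and $x$ is the set of chambers whose closure contains $|x|$. If $x$ has type $J$, its cone has dimension $\dim x=|I\setminus J|$.

Let $\bar x$ be the facet with cone $-|x|$. Let $x\circ p$ be the facet containing $\xi+\varepsilon\xi'$, for $\xi\in|x|$, $\xi'\in|p|$ and small $\varepsilon>0$. For a chamber $z$, the chamber $x\circ z$ lies on a minimal gallery from $z$ to any $y\in x$. Hence
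$$\Phi_{z,y}=\Phi_{z,x\circ z}\Phi_{x\circ z,y}\qquad(y\in x).\tag{2.2}$$

If $f$ is fixed, the cones of the fixed facets $x\subset f$ partition $\mathfrak a_f^w$. Those of dimension $d_f=\dim\mathfrak a_f^w$ are called *top* facets.

**Lemma 2.1** (Witt's identity). For facets $p,z\subset f$, the sum $\sum_{x:\,x\circ p=z}(-1)^{\dim x}$ equals $(-1)^{\dim z}$ if $-|p|$ is a face of $|z|$, and is $0$ otherwise.

*Proof.* Choose a base in which $|z|$ is given by $\alpha_i=0$ for $i\in J$ and $\alpha_i>0$ otherwise. There are no terms unless $\alpha_i(p)=0$ for all $i\in J$. In that case the terms are the faces of $|z|$ cut out by the subsets of $\{\alpha_i:\alpha_i(p)>0\}$. Their alternating sum vanishes unless this set is empty. ∎

### 2.3. Glued complexes

Let $\mathcal D_f$ be the category of tuples $(A_y)_{y\in f}$ in $D(X)$ with unital, associative maps $\Phi_{z,y}A_y\to A_z$. The tuples with perverse components form a finite length abelian category $\mathcal A_f$, and $\mathcal A_W=\mathcal A$.

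We do not need a triangulated structure on $\mathcal D_f$. By a *triangle* we mean a diagram $A'\to A\to A''\to A'[1]$ in $\mathcal D_f$ that is distinguished in each component. Since the $\Phi_y$ are right t-exact, [BBD, 1.1.9] shows that perverse truncations, and short exact sequences in $\mathcal A_f$, give functorial triangles. In particular we have functors ${}^pH^i:\mathcal D_f\to\mathcal A_f$.

For $x\subset f$, restriction $j_x^*:\mathcal D_f\to\mathcal D_x$ has a left adjoint with
$$(j_{x!}B)_z=\Phi_{z,x\circ z}B_{x\circ z};\tag{2.3}$$
compare [P, §7.1]. For a chamber $y$, this is the *free* object $j_{y!}B=(\Phi_{z,y}B)_z$. In general $j_{x!}B$ is the coequalizer of
$$\bigoplus_{y,y'\in x}j_{y'!}\Phi_{y',y}B_y\rightrightarrows\bigoplus_{y\in x}j_{y!}B_y.$$
Indeed, by (2.2), the $z$-component of this diagram is $\Phi_{z,x\circ z}$ applied to the canonical split coequalizer presenting $B_{x\circ z}$. Every functor preserves split coequalizers, so the coequalizer exists in $\mathcal D_f$ and satisfies (2.3).

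By (2.3), $j_{x!}$ preserves triangles and commutes with convolution. Put $p_x=j_{x!}j_x^*$.

### 2.4. Grothendieck groups

For fixed $f$, let $K_f$ be the Grothendieck group of objects of $\mathcal A_f$ with $\sigma$-structure. An object of $\mathcal D_f$ with $\sigma$-structure has the class $\sum(-1)^i[{}^pH^i]$, which is additive in triangles. Functors that preserve triangles and commute with $\sigma$ therefore act on these groups, compatibly with composition. So $K_f$ is a module over the Grothendieck ring $\mathcal R$ of Weil sheaves on $(\tilde G,F)$. For fixed $x\subset f$, the maps $j_x^*$ and $j_{x!}$ are $\mathcal R$-linear.

Let $\bar K_f$ be the quotient of $K_f\otimes_{\mathbb Z}\mathbb C$ by the relations $[A,\lambda\phi]=\lambda[A,\phi]$. Define $\bar{\mathcal R}$ likewise. On these spaces $v=\sqrt q$. A direct sum of at least two objects cyclically permuted by $\sigma$ has class $0$ in $\bar K_f$, because it is invariant under rescaling by a nontrivial root of unity. Thus $\bar K_f$ has a basis indexed by the $\sigma$-fixed simple objects of $\mathcal A_f$.

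Everything applies equally to $(q^n,w^n,\sigma^n)$. Linear independence of the sequences $(\lambda^n)_n$ shows that
$$K_f\longrightarrow\prod_{n\ge1}\bar K_f(\sigma^n)\quad\text{is injective.}\tag{2.4}$$

**Lemma 2.2.** Let $x\subset f$, $B\in\mathcal A_x$ and $A\in\mathcal A_f$.

(a) If $j_{x!}B$ is perverse, then $\operatorname{Ext}^i(j_{x!}B,A)=\operatorname{Ext}^i(B,j_x^*A)$.

(b) A free object $A'\in\mathcal D_f$ with perverse components has finite projective dimension, and naturally $\operatorname{Ext}^i(A',A)=\operatorname{Hom}_{\mathcal D_f}(A',A[i])$.

(c) If $x$ and $f$ are fixed, then $j_{x!}K_x^{\rm fp}\subset K_f^{\rm fp}$.

*Proof.* Call $B$ *adapted* if $j_{x!}B$ is perverse. Cover $X$ by finitely many $T$-stable affine open sets $X_i$ defined over $\mathbb F_q$. Let $B_{y,i}$ be the extension by zero of $B_y|_{X_i}$. Then $B$ is a quotient of $\bigoplus_{y\in x,i}j_{y!}B_{y,i}$, which is adapted by (2.1).

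Adapted objects are closed under kernels of surjections, and $j_{x!}$ is exact on them. They therefore compute the left derived functor of ${}^pH^0j_{x!}$, and derived adjunction gives (a).

For (b), apply (a) to a chamber. Then use $D^b(\operatorname{Perv}X)=D(X)$ [Be] and the finite cohomological dimension of $X$.

The covers above respect $\sigma$-structures and have finite projective dimension by (b). Bounded amplitude makes a sufficiently high syzygy adapted. So every $B$ has a finite adapted resolution. If $B$ has finite projective dimension, so do all its terms. This proves (c). ∎

### 2.5. Supports and weights

By [P, §1.3], the components of a simple object of $\mathcal A_f$ are simple or zero. Each simple perverse sheaf $\mathcal P$, placed at $y$, extends to a unique simple object, its middle extension. The component of that object at $sy$ is $j^*\mathrm{FT}j_{!*}\mathcal P$. It follows that the simple objects of $\mathcal A_x$ are the nonzero restrictions of those of $\mathcal A_f$, without repetition.

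Call a simple object *degenerate* if one of its components is zero. We also call its nonzero components degenerate. Let $K_f^{\rm deg}\subset K_f$ and $\bar K_f^{\rm deg}\subset\bar K_f$ be spanned by the objects with only degenerate constituents.

**Lemma 2.3.** Let $A\in\mathcal A_f$ be simple. Let $C_A$ be the union of the closed chambers $y$ with $A_y\ne0$.

(a) The cone $C_A$ is convex.

(b) If $A$ is $\sigma$-fixed, then $C_A$ contains a top facet. If $A$ is also degenerate, then $H_c^*(C_A\cap\mathfrak a_f^w)=0$; in particular $d_f>0$.

(c) Suppose $A$ has a Weil structure over a finite field, and $A_y\neq0$ has weight $\mu$. Then all nonzero components have weight $\mu$. For every $z$, the constituents of the cone of $\Phi_{z,y}A_y\to A_z$ are degenerate of weight $<\mu$.

(d) In the situation of (c), $p_xA=0$ if $|x|\not\subset C_A$. Otherwise its constituents are $A$, once, and degenerate objects of weight $<\mu$.

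*Proof.* (a) This is Polishchuk's support theorem. If $A_y$ and $A_z$ are nonzero, then ${}^pH^0\Phi_{z,y}A_y\to A_z$ is onto. This map factors through ${}^pH^0\Phi_{z,y'}A_{y'}$ for each $y'$ on a minimal gallery from $y$ to $z$. So the support is gallery-convex, hence an intersection of root half-spaces.

(b) Averaging gives a $w$-fixed interior point $\xi$ of $C_A$, which proves the first claim. If $C_A\ne\mathfrak a_f$, then $-\xi\notin C_A$. So $C_A\cap\mathfrak a_f^w$ is a proper closed convex cone of full dimension in $\mathfrak a_f^w$. It is homeomorphic to a closed half-space.

(c) Let $\mathcal P$ be simple of weight $\mu$. The cone of $j_!\mathcal P\to j_{!*}\mathcal P$ is supported on the zero section, has weights $\le\mu$, and lies in perverse degrees $\le-1$. Its constituents thus have weight $<\mu$. Their Fourier transforms are pulled back from the base, so they are degenerate.

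This proves the claim for adjacent chambers. It also shows that $\Phi_s$ preserves the class of complexes with degenerate constituents of weight $<\mu$. Now induct along a minimal gallery. By (a), the gallery cannot re-enter the support after leaving it.

(d) Use (2.3) and (c). If the support meets $x$ and $A_{x\circ z}=0$, then $A_z=0$ by (a). ∎

## 3. Radon transforms

Fix $J\subset I$. Let $U_+$ and $U_-$ be the unipotent radicals of the standard parabolic subgroup of type $J$ in $L_I$ and of its opposite. Put $k=\dim U_+$ and $\tau=w_Iw_J$, where $w_I,w_J$ are the longest elements.

For a connected unipotent subgroup $U'$, write $e_{U'}$ both for $\overline{\mathbb Q}_{\ell,U'}[2\dim U'](\dim U')$ and for its trace function, the averaging idempotent. Put $e_\pm=e_{U_\pm}$ and $\eta=e_+e_-e_+$.

**Lemma 3.1.** In $\mathbb C[G(\mathbb F_q)]$ we have $e_+\prod_{i=0}^{2N}(\eta-q^{-i})=0$.

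*Proof.* We first prove a variant of an identity of Kawanaka [Kw]. For a rational parabolic subgroup $Q\subset L_I$, write $e_Q$ for the idempotent of its unipotent radical $R_u(Q)$, and $\operatorname{rk}Q$ for its semisimple rank. Put
$$\mathsf d_I=\sum_Q(-1)^{\operatorname{rk}Q}e_Q.$$
Let $P=L_JU_+$. The parabolic subgroup $Q\circ P=(Q\cap P)R_u(Q)$ has unipotent radical $R_u(Q)(Q\cap U_+)$. Hence $e_Qe_+=e_{Q\circ P}e_+$.

Group the terms of $\mathsf d_Ie_+$ according to $Q\circ P$, and apply Lemma 2.1 in an apartment. Only the subgroups contained in an opposite of $P$ survive. The opposites form a torsor under $U_+(\mathbb F_q)$, so
$$\mathsf d_Ie_+=q^k\,\mathsf d_J\,\eta.$$

The element $\mathsf d_I$ is central. Taking traces shows that it acts on an irreducible character $\pi$ by $(D\pi)(1)/\pi(1)$, where $D$ is Alvis–Curtis duality. Put $N_I=\ell(w_I)$. The degree polynomial $g(t)$ of $\pi$ has degree at most $N_I$, and is a constant times a power of $t$ times cyclotomic polynomials. Duality replaces it by $\pm t^{N_I}g(t^{-1})$ [GM, §§2.3, 3.4]. So the ratio is $\pm q^i$ with $|i|\le N_I$.

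On the image of $e_+$, the eigenvalues of $\eta$ are therefore $\pm q^{-i}$ with $i\le k+N_I+N_J\le2N$. Finally, $\eta$ is a positive semidefinite self-adjoint contraction. So it is diagonalizable, the sign is $+$, and $i\ge0$. ∎

Let $\kappa$ be the $!$-direct image of $\mathcal L_\psi(t(b-1))[2](1)$ under $\mathbb G_m^2\to\mathbb G_m$, $(t,b)\mapsto b$. Comparison with the integral over $t\in\mathbb A^1$ gives an exact sequence of perverse sheaves
$$0\to\overline{\mathbb Q}_\ell[1](1)\to\kappa\to\delta_1\to0.\tag{3.1}$$
Let $\gamma\in D(T)$ be the convolution of the sheaves $\alpha^\vee_*\kappa$ over the roots $\alpha$ of $U_+$.

Below, an integral denotes the corresponding $!$-direct image. Define an endofunctor of $D(X)$ by
$$(\mathsf R\mathcal P)(g)=\int_{U_+\times U_-}\mathcal P(gu_+u_-).$$

**Lemma 3.2.**

(a) Over $\mathbb F_q$ we have $\Phi_{\tau^{-1}}\Phi_\tau\mathsf R\mathcal P\cong\gamma*\mathcal P[-2k](-k)$, with $T$ acting on $X$ on the right.

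(b) $\operatorname{End}(\gamma)=\mathbb C$.

*Proof.* (a) Put $(R_s^\pm\mathcal P)(p)=\int_{\langle p',p\rangle=\pm1}\mathcal P(p')$. These are the functors $\int_{U_s}\mathcal P(gu\dot s^{\pm1})$, for a suitable lift $\dot s$. The integral of $\mathcal L_\psi(\langle p,p''\rangle)$ over the affine line $\{p:\langle p',p\rangle=\pm1\}$ vanishes unless $p''=tp'$. On that locus it is $\mathcal L_\psi(\mp t)[-2](-1)$. Thus
$$\Phi_sR_s^\pm\cong\text{convolution with }\mathcal L_\psi(\mp t)\text{ along }\alpha_s^\vee.\tag{3.2}$$

Take a reduced word $\tau=s_k\cdots s_1$. The roots $\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$ are those of $U_+$, and
$$\mathsf R=R^+_{s_1}\cdots R^+_{s_k}R^-_{s_k}\cdots R^-_{s_1}.$$
Apply (3.2) repeatedly, starting from the middle of $\Phi_{\tau^{-1}}\Phi_\tau\mathsf R$, and move the torus convolutions to the left. For each $i$ we obtain $\mathcal L_\psi(-t)$ along $-\beta_i^\vee$ and $\mathcal L_\psi(t)$ along $\beta_i^\vee$. Their convolution is $\beta^\vee_{i*}\kappa[-2](-1)$.

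(b) For any action of $\mathbb G_m$, convolution with $\mathcal L_\psi[1]$ is t-exact, because its pullback along the action map is a Fourier transform restricted to $\mathbb G_m$. So $\gamma$ is perverse. For the same reason $\pi_{\alpha!}\gamma$ is perverse, where $\pi_\alpha:T\to T/\alpha^\vee(\mathbb G_m)$.

By (3.1), the constituents of $\gamma$ are $\delta_1$, once, and sheaves $\pi_\alpha^*\mathcal P[1]$ with $\mathcal P$ perverse. We have
$$\operatorname{Hom}(\gamma,\pi_\alpha^*\mathcal P[1])\cong\operatorname{Hom}(\pi_{\alpha!}\gamma,\mathcal P[-1])=0.$$
Thus $\delta_1$ is the only simple quotient of $\gamma$. Since it occurs once, every endomorphism is scalar. ∎

## 4. Whittaker coefficients

Let $f$ be a fixed facet of type $I$. Put $\tilde L=L_IH$ and $\tilde P=P_IH$. The group $\tilde L$ has connected centre. Let $U_I^-$ be the negative maximal unipotent subgroup of $L_I$, of dimension $N_I$. We identify it with its closed orbit through the base point of $X$.

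For $s\in I$, write the symplectic form in $SL_2$-coordinates as $\epsilon_s(p_1p_2'-p_2p_1')$. Direct integration shows that the sheaf $\mathcal L_\psi(\epsilon_sp_2)$ on the line $p_1=1$ is its own Fourier transform. Let $\xi:U_I^-\to\mathbb G_a$ be the nondegenerate character with coefficients $\epsilon_s$, and put
$$\mathcal W=\mathcal L_\psi(\xi)[N_I](N_I/2)\in\operatorname{Perv}(X).$$
The line is closed and misses the origin. So $\Phi_s\mathcal W\cong\mathcal W$, and the gluing map $\Phi_s^2\mathcal W\to\mathcal W$ is invertible.

It follows that $\mathcal W_f=j_{y!}\mathcal W$ is a simple object of $\mathcal A_f$, all of whose components are $\mathcal W$. It is free at *every* $y\in f$, and it is $\sigma$-fixed. Choose a $\sigma$-structure of weight $0$, and put
$$a=\dim\tilde G-\dim X=N+r,\qquad\Omega_f=\mathcal W_f[a](a/2),\qquad\omega_f=[\Omega_f].$$
Write $e_\psi$ for $\mathcal L_\psi(\xi)[2N_I](N_I)\in D(\tilde G)$ and for its trace function. Write $e_P$ for the idempotent of the unipotent radical of $P_I$. The natural maps $\delta_1\to e_\psi$ and $\delta_1\to e_P$ become invertible after convolution with $\mathcal W_f$.

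**Lemma 4.1.**

(a) The functor $\mathcal G\mapsto\mathcal G*\mathcal W_f$ from $D(H)$ to $\mathcal D_f$ is fully faithful. Its essential image contains $e_\psi*\delta_l*\mathcal W_f$ for every $l\in\tilde L$.

(b) The functor $\mathcal F\mapsto\mathcal F*\Omega_f$ has a right adjoint $\mathrm{Wh}_f:\mathcal D_f\to D(\tilde G)$. This adjoint respects $\sigma$-structures and left convolution, preserves perversity and weights, and kills degenerate simple objects.

(c) The ring $\mathcal R$ is spanned by perverse sheaves $\mathcal F$ for which $\mathcal F*\mathcal W_f$ is perverse. Hence $\mathcal R\omega_f\subset K_f^{\rm fp}$.

*Proof.* Every $\mathcal F*\mathcal W_f$ is free at every $y\in f$. So maps out of it can be computed in any single component.

(a) The $y$-component of $\mathcal G*\mathcal W_f$ is the extension by zero of $\mathcal W\boxtimes y_*\mathcal G$ from the big cell $U_I^-\times T\subset P_I/U$. This gives full faithfulness, since $U_I^-$ is an affine space. Every $(U_I^-,\mathcal L_\psi(\xi))$-equivariant complex on $P_I/U$ has this form, because $\xi$ is nontrivial on the stabilizer of each point outside the big cell.

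(b) Let $\mathrm{act}:\tilde G\times U_I^-\to X$ be the $y$-th action map, and let $\mathrm{pr}$ be the projection to $\tilde G$. The map $\mathrm{act}$ is smooth of relative dimension $a+N_I$. So the right adjoint is
$$\mathrm{Wh}_f(A)=\mathrm{pr}_*\bigl(\mathcal L_\psi(-\xi)\otimes\mathrm{act}^*A_y\bigr)[a+N_I]\bigl(\tfrac{a+N_I}2\bigr).\tag{4.1}$$
It commutes with $\sigma$ by uniqueness of adjoints. It kills $A$ if some $A_y$ is zero.

The pullback of $A_y$ to $\tilde G$ is right $U$-equivariant. By [BBM], nondegenerate Whittaker averaging of a complex equivariant for the opposite maximal unipotent subgroup is clean. That is, $\mathrm{pr}_!\to\mathrm{pr}_*$ is invertible in (4.1). The proof works in every characteristic: one compactifies $U_I^-$ to the flag variety of $L_I$, and the stabilizer argument of (a) kills the boundary terms.

Since $\mathrm{pr}$ is affine, $\mathrm{Wh}_f$ preserves perversity, and by Deligne's theorem it preserves purity. The canonical map $\mathcal F*\mathrm{Wh}_fA\to\mathrm{Wh}_f(\mathcal F*A)$ is invertible, as one sees by writing (4.1) with $\mathrm{pr}_!$.

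(c) We adapt the proof of [Be, Lemma 3.3]. Embed the affine variety $\tilde G/H$ in a projective space $\mathbb P$. Let $j$ be the inclusion of the complement of a hyperplane, and put $\mathcal J=j_*\overline{\mathbb Q}_\ell$. For a given complex $\mathcal P$ on a variety over $\mathbb P$, the map $\mathcal P\otimes\mathcal J\to j_*j^*\mathcal P$ is invertible for a general hyperplane. Indeed, this holds for the universal hyperplane, which is locally a product over $\mathbb P$, and generic base change applies.

Let $\mathcal F$ be a Weil perverse sheaf on $\tilde G$. The map
$$\tilde G\times U_I^-\to\mathbb P\times X,\qquad(g,u)\mapsto(gH,\ g\cdot_yuU),$$
is affine and injective. So the $!$-direct image $\mathcal P$ of $\mathcal F\boxtimes\mathcal W$ is perverse. For a general hyperplane, $\mathcal F$ embeds in the perverse sheaf $\mathcal F'=\mathcal F\otimes\mathcal J=j_*j^*\mathcal F$, and
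$$(\mathcal F'*\mathcal W_f)_y=\mathrm{pr}_{X*}j_*j^*\mathcal P\in{}^pD^{\le0}$$
by Artin's theorem. The same theorem shows that $-*\mathcal W_f$ is left t-exact. So $\mathcal F'*\mathcal W_f$ is perverse.

Summing over the Frobenius conjugates of the hyperplane, we embed $\mathcal F$ in a Weil perverse sheaf with this property. Repeat with the cokernel. By bounded amplitude, after finitely many steps the cokernel has the property too. Lemma 2.2(b) gives the last assertion. ∎

Let $\mathfrak M_f\subset\mathbb C[\Gamma]$ be the left ideal spanned by the trace functions of $\mathrm{Wh}_f(K_f)$. Let $\mathsf b\in\mathfrak M_f$ be the trace function of $\mathrm{Wh}_f(\omega_f)$. We write $e_\theta$ and $e_\rho$ for the central idempotents of irreducible characters of $H^F$ and $\tilde L^F$.

**Proposition 4.2.** For each character $\theta$ of $H^F$ there is a generic irreducible character $\tilde\rho=\tilde\rho_{f,\theta}$ of $\tilde L^F$ such that, with $\varepsilon_\theta=e_Pe_{\tilde\rho}e_\psi$,
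$$\mathfrak M_fe_\theta=\mathbb C[\Gamma]\varepsilon_\theta\cong\operatorname{Ind}_{\tilde P^F}^\Gamma\tilde\rho,\qquad\mathsf be_\theta=\lambda_\theta\varepsilon_\theta.$$
Here $\lambda_\theta=q^{-\deg g}g(q)$ for a monic divisor $g\in\mathbb Z[t]$ of $\prod_i(t^{d_i}-1)$.

*Proof.* Let $A\in\mathcal A_f$ have a $\sigma$-structure pure of weight $0$, and let $\varphi_A$ be the trace function of $\mathrm{Wh}_fA$. These functions span $\mathfrak M_f$. Adjunction, the trace formula and (W2) give
$$\sum_i(-1)^i\operatorname{tr}\bigl(\operatorname{Hom}_{\mathcal D_f}(\mathcal F*\Omega_f,A[i])\bigr)=(t_{\mathcal F},\varphi_A),\tag{4.2}$$
with traces taken as in the definition of $\chi$.

Suppose $\mathcal F*\Omega_f\cong\mathcal F'*\Omega_f$ compatibly with $\sigma$. Applying (4.2) to all left translates gives $\varphi_A\,(t_{\mathcal F}-t_{\mathcal F'})^*=0$, where $*$ is the adjoint in the group algebra. So $e_P$ and $e_\psi$ act as the identity on the right of $\mathfrak M_f$. By Lemma 4.1(a), each element of $e_\psi\mathbb C[\tilde L^F]e_\psi$ acts on the right like an element of $\mathbb C[H^F]$. It thus acts by a scalar on $\mathfrak M_fe_\theta$.

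The Gelfand–Graev representation is multiplicity free, so this algebra is the sum of the lines $\mathbb Ce_\rho e_\psi$ over generic $\rho$. Hence $\mathfrak M_fe_\theta\subset\mathbb C[\Gamma]\varepsilon_\theta$ for a single $\tilde\rho$.

Now take $A=\mathcal W_f$ and $\mathcal F$ a skyscraper sheaf in (4.2). Comparing supports shows that $\mathsf b$ is supported on $\tilde P^F$ and vanishes on $H^F\setminus\{1\}$. Also $\mathsf b(1)=q^{-a}$, since $\operatorname{Ext}^*(\mathcal W,\mathcal W)=\mathbb C$. As $e_\psi\mathsf b=\mathsf b$, we have
$$\mathsf be_\theta\in e_\psi\mathbb C[\tilde P^F]\varepsilon_\theta=\mathbb C\varepsilon_\theta.$$
Evaluation at $1$ gives
$$\lambda_\theta=\frac{q^{-a}|\tilde P^F|}{|H^F|\dim\tilde\rho}=\frac{q^{-a}|P_I(\mathbb F_q)|}{\dim\tilde\rho}\ne0.$$
In particular $\mathfrak M_fe_\theta=\mathbb C[\Gamma]\varepsilon_\theta$.

A generic character has degree $|\tilde L^F|_{p'}|C^F|_p/|C^F|_{p'}$, where $C$ is a connected semisimple-element centralizer in the dual group [C, §8.4]. Write $|C^F|/|H^F|=q^ng(q)$ using order polynomials, where $n$ is the number of positive roots of $C$. Then $g$ is monic of degree $n+r$ and divides $\prod(t^{d_i}-1)$. Substitution gives $\lambda_\theta=q^{-n-r}g(q)$. ∎

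**Proposition 4.3.** On nondegenerate simple objects fixed by a power of $\sigma$, the functor $\mathrm{Wh}_f$ takes simple values and is injective on isomorphism classes.

*Proof.* The statement is geometric. We may therefore extend the field, assume $w=1$, and let $q$ run through larger extensions. We work in one component $y$.

On $\mathbb C[X(\mathbb F_q)]$ each $\Phi_s$ is a self-adjoint contraction, being the compression of a unitary involution. The Mellin transform of $t_\kappa=\delta_1-q^{-1}$ takes the values $1$ and $q^{-1}$. So Lemmas 3.1 and 3.2(a), with $J=\varnothing$, show that the eigenvalues of $\Phi_{w_I}^2$ are integer powers of $q$. Those different from $1$ are at most $q^{-1}$.

*Claim: the $1$-eigenspace of $\Phi_{w_I}^2$ is the $\Gamma$-span of $t_{\mathcal W}$.*

The operators act fibrewise over $G/P_I$. It is therefore enough to treat the $1$-eigenspace $E$ in the space of functions on $(P_I/U)(\mathbb F_q)$. The space $E$ is stable under $\Phi_s$ for $s\in I$, because the full twist is central in the braid group. Each $s\in I$ ends a reduced word for $w_I$, so $\Phi_s$ preserves norms on $E$. Hence $\Phi_s^2=1$ on $E$, and $W_I$ acts on $E$.

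The $\theta$-part $E_\theta$ is a summand of a principal series representation of $\tilde L^F$. The endomorphisms of that principal series are spanned by the standard intertwiners, which are products of operators $R_s^\pm$. They are indexed by the stabilizer in $W_I$ of the inducing character. By (3.2), they act on $E_\theta$ as multiples of the corresponding elements of $W_I$.

Since $\tilde L$ has connected centre, the stabilizer is generated by reflections in roots on whose coroots the character is trivial [DL, 5.13]. Such a reflection acts trivially on $E_\theta$. To see this, conjugate it to a simple reflection $s$. On $\alpha_s^\vee$-invariant functions, $\Phi_s$ is fibrewise the operator
$$\varphi\mapsto\varphi-q^{-1}\sum_{\mathbb P^1(\mathbb F_q)}\varphi,$$
whose eigenvalues are $1$ and $-q^{-1}$. Only the first can occur in $E$.

So $E_\theta$ has only scalar endomorphisms and is irreducible. It contains $e_\theta t_{\mathcal W}\neq0$. This proves the claim.

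By (4.1), $\mathrm{Wh}_f$ acts on functions as the adjoint of $\varphi\mapsto\varphi\cdot t_\Omega$. So $\mathrm{Wh}_f^*\mathrm{Wh}_f$ has the eigenspace of the claim as its image. Its nonzero eigenvalues are the numbers $\lambda_\theta=1+O(q^{-1})$, with a uniform error term.

Let $A,B$ be nondegenerate simple objects, normalized to weight $0$. By Lemma 2.3(c), the cone of $\Phi_{w_I}^2A_y\to A_y$ has constituents of negative weight. Hence $\|\Phi_{w_I}^2t_{A_y}-t_{A_y}\|\to0$ by (W2). The spectral gap shows that the distance from $t_{A_y}$ to the $1$-eigenspace tends to $0$, and likewise for $B$. Therefore
$$(\varphi_A,\varphi_B)=(t_{A_y},t_{B_y})+o(1).$$
By (W2), $\dim\operatorname{Hom}(\mathrm{Wh}_fA,\mathrm{Wh}_fB)=\dim\operatorname{Hom}(A_y,B_y)$. Pure perverse sheaves are geometrically semisimple, so the result follows. ∎

Put $\Pi(t)=\prod_g\bigl(t-v^{-2\deg g}g(v^2)\bigr)$, with $g$ running over the monic divisors of $\prod(t^{d_i}-1)$ in $\mathbb Z[t]$. Since $d_i\le2N$, the element $\Pi(0)$ divides a power of $\Delta$.

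**Corollary 4.4.**

(a) $\Pi(0)K_f\subset\mathcal R\omega_f+K_f^{\rm deg}$.

(b) The map $\mathrm{Wh}_f$ embeds $\bar K_f^{\rm nd}=\bar K_f/\bar K_f^{\rm deg}$ as a direct summand of the left module $\bar{\mathcal R}$.

*Proof.* By Proposition 4.3, the kernel of $\mathrm{Wh}_f$ is exactly the degenerate part, both on $K_f$ and on $\bar K_f$. Define the $\mathcal R$-linear operator $\Xi(b)=\mathrm{Wh}_f(b)\,\omega_f$. Then
$$\mathrm{Wh}_f(\Pi(\Xi)b)=\mathrm{Wh}_f(b)\,\Pi(\mathrm{Wh}_f\omega_f).$$
By Proposition 4.2, the right side has zero trace function over every finite extension. It vanishes by (W1). So $\Pi(\Xi)K_f\subset K_f^{\rm deg}$, which gives (a).

Since $\Pi(0)\neq0$ at $v=\sqrt q$, the operator $\Xi$ is invertible on $\bar K_f^{\rm nd}$. It factors through $\mathrm{Wh}_f$, which gives (b). ∎

## 5. The degenerate part

Keep $f$ fixed of type $I$. For $J\subset I$, the functor $p_J=\bigoplus p_x$, summed over the facets $x\subset f$ of type $J$, commutes with $\sigma$. Define an operator on $K_f$ by
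$$\iota=\sum_{J\subset I}(-1)^{|I\setminus J|}p_J.$$
It is the Euler characteristic of Polishchuk's augmented canonical complex.

**Proposition 5.1.** The operator $\prod_{i=1}^{2N}(\iota^2-v^{-2i})$ kills $K_f^{\rm deg}$.

*Proof.* **Step 1: reduction to top facets.** On $\bar K_f$ we have $\iota=\sum_{x\text{ fixed}}(-1)^{\dim x}p_x$. Let $c$ be a top facet. For $z\in c$ we have $(x\circ c)\circ z=x\circ z$. So by (2.3), the natural map $p_{x\circ c}\to p_x$ becomes invertible after applying $j_c^*$. Lemma 2.1 then gives $j_c^*\iota=(-1)^{d_f}j_c^*p_{\bar c}$. Applying this twice,
$$j_c^*\iota^2=Mj_c^*,\qquad M=j_c^*j_{\bar c!}j_{\bar c}^*j_{c!}.\tag{5.1}$$
By Lemma 2.3(b), the maps $j_c^*$ are jointly injective on $\bar K_f$. The same lemma gives $\bar K_c^{\rm deg}=0$, since $d_c=0$. So $\bar K_c=\bar{\mathcal R}\omega_c$ by Corollary 4.4(a).

**Step 2: the eigenvalues of $M$.** Let $c$ have type $J$, use the notation of §3, and choose $y\in c$. Then $\bar c\circ y=\tau y$ and $c\circ(\tau y)=y$. By (2.2), the functor $M$ takes $j_{y!}\mathcal P$ to $j_{y!}\Phi_{\tau^{-1}}\Phi_\tau\mathcal P$.

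Let $\mathcal W$ now be the Whittaker sheaf for $J$. The group $L_J$ normalizes $U_\pm$, and $L_I$ normalizes the unipotent radical of $P_I$. A change of variables therefore gives $\eta*\mathcal W\cong\mathsf R\mathcal W[4k](2k)$. By Lemma 3.2(a),
$$M(\eta*\mathcal W_c)\cong\gamma*\mathcal W_c[2k](k)\tag{5.2}$$
in $\mathcal D_c$, where $\gamma$ has been transported to $H$ by $y^{-1}$.

The coroots defining this $\gamma$ are permuted by $w$. So $\gamma$ has a natural Weil structure, as the direct image of $\kappa^{\boxtimes k}$ from $\prod_O\operatorname{Res}_{\mathbb F_{q^{|O|}}/\mathbb F_q}\mathbb G_m$, where $O$ runs over the orbits. Its trace function is the direct image of $\prod_O(\delta_1-q^{-|O|})$. The Mellin transform of this function takes values $q^{-i}$ with $0\le i\le k$. The same holds over every extension, as does Lemma 3.1. By (W1), in $\bar{\mathcal R}$ we have
$$\prod_{i=0}^k(\gamma-q^{-i})=0,\qquad e_+\prod_{i=0}^{2N}(\eta-q^{-i})=0.$$

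By Lemmas 3.2(b) and 4.1(a), the objects in (5.2) have only scalar endomorphisms. Their $\sigma$-structures therefore differ by a scalar $\zeta$. This scalar is a root of unity, because the isomorphism at $y$ is defined over $\mathbb F_q$ and a power of $\sigma$ is an ordinary Frobenius. Thus
$$M\omega_c=\zeta q^{-k}\eta^{-1}\gamma\,\omega_c,$$
with $\eta$ inverted on $e_+\bar K_c$. The elements $\eta$ and $\gamma$ commute, and $M$ is $\bar{\mathcal R}$-linear. As $k\le N$, the operator $\prod_{|i|\le2N}(M-\zeta q^i)$ kills $\omega_c$, and hence all of $\bar K_c$.

The operator $M$ fixes the nonzero vector $j_c^*[\mathcal W_f]$, because $p_x\mathcal W_f=\mathcal W_f$ for all $x$. So $\zeta=1$. Now use (5.1) for every power of $\sigma$, together with (2.4). We obtain
$$\prod_{|i|\le2N}(\iota^2-v^{2i})=0\quad\text{on }K_f.\tag{5.3}$$

**Step 3: weights.** By Lemma 2.3(c), $K_f$ is graded by weight. By Lemma 2.3(d), $\iota$ preserves $K_f^{\rm deg}$ and does not raise weights. In $\bar K_f$, its weight-preserving part multiplies a fixed degenerate simple object $A$ by
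$$\sum_{|x|\subset C_A\cap\mathfrak a_f^w}(-1)^{\dim x}.$$
This sum is $0$ by Lemma 2.3(b). The same holds for all powers of $\sigma$. By (2.4), $\iota$ strictly lowers weights on $K_f^{\rm deg}$.

Multiplication by $v$ raises weights. Looking at the term of highest weight shows that $\iota^2-v^{2i}$ is injective on $K_f^{\rm deg}$ for $i\ge0$. Cancel these factors from (5.3). ∎

## 6. Proof of Theorem A

**(i)** Since $p_I=1$, the image of $\iota^2-1=(\iota-1)(\iota+1)$ lies in $\sum_{J\subsetneq I}p_JK_f$. Reduce the polynomial of Proposition 5.1 modulo $\iota^2-1$, and combine with Corollary 4.4(a). This gives
$$\Delta\,\Pi(0)\,K_f\subset\mathcal R\omega_f+\sum_{J\subsetneq I}p_JK_f.\tag{6.1}$$

We show that $(\Delta\Pi(0))^{|I|+1}K_f\subset K_f^{\rm fp}$ by induction on $|I|$, for all $q,w,f$ at once. The first term of (6.1) lies in $K_f^{\rm fp}$ by Lemma 4.1(c).

Split $p_J$ according to the $w$-orbits of facets. An orbit of length $n$ through $x$ contributes the image of $j_{x!}j_x^*$, taken with its $\sigma^n$-structure, under $B\mapsto\bigoplus_{i<n}\sigma^iB$. This last functor preserves finite projective dimension and commutes with Tate twists. The induction hypothesis for $(q^n,w^n,x)$ and Lemma 2.2(c) complete the step.

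The functors $j_x^*$, $j_{x!}$, $\mathrm{Wh}_f$ and $-*\Omega_f$ preserve $\mathcal L$-monodromicity for the action of $H$. So do the resolutions in Lemmas 2.2 and 4.1(c), since they use $H$-stable open sets. This proves the monodromic statement.

In $\bar K_f$ only fixed facets contribute to $p_J$. So the same induction gives
$$\bar K_W=\sum_{x\text{ fixed}}\bar{\mathcal R}\,j_{x!}\omega_x.\tag{6.2}$$

**(ii)** We extend the computation of [P, Appendix]. Let $O$ be the constant perverse sheaf of weight $0$ on $X$. Let $O_y$ be the simple object whose only nonzero component is $O$ at $y$. Since $\Phi_sO=O[1](1)$,
$$j_{y!}[O]=\sum_z(-v^{-2})^{\ell(zy^{-1})}[O_z].$$

Suppose $g(v)[O_1]\in K^{\rm fp}$. Verdier duality, which replaces $\psi$ by $\psi^{-1}$, gives $g(v^{-1})[O_1]=\sum n_i[B_i]$ with each $B_i$ of finite injective dimension. Put
$$\lambda(A)=\sum_{i,n}n_i(-1)^n[\operatorname{Ext}^n(A,B_i)^*]\in\mathbb Z[v^{\pm1}].$$
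Here a Frobenius eigenvalue $q^{j/2}$ is recorded as $v^j$, and other eigenvalues are discarded. This is a $\mathbb Z[v^{\pm1}]$-linear form on $K_0$. Lemma 2.2 and the equality $[H^*(X)]=\prod(1-v^{2d_i})$ give
$$\sum_z(-v^{-2})^{\ell(zy^{-1})}\lambda(O_z)=\delta_{y,1}\,g(v)\prod_i(1-v^{-2d_i}).$$

By Varchenko's formula [V], $\det(t^{\ell(zy^{-1})})_{y,z}$ contains the factor $1-t^{2N}$. Its exponent is the beta invariant of the reflection arrangement, which is positive for irreducible $W$. So the matrix above is singular at $v=v_0$. By translation symmetry, it has a left null vector with nonzero entry at $y=1$. Hence $g(v_0)\prod(1-v_0^{-2d_i})=0$. Since $d_i\le2N/r<2N$, we conclude that $g(v_0)=0$. ∎

## 7. Proof of Theorem B

### The pairing is well defined

If $A$ has finite projective dimension, $\chi(A,-)$ is additive on all objects. If $B$ has finite injective dimension, $\chi(-,B)$ is additive on all objects. By Theorem A and Verdier duality, both families span after specializing $v$. So $\chi$ has a unique bilinear extension, and it factors through $\bar K_W$ in the first variable.

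Let $\mathcal I$ be the kernel of the surjective trace map $\bar{\mathcal R}\to\mathbb C[\Gamma]$. Put $Y_f=\bar K_f/\mathcal I\bar K_f$.

### A split resolution

For fixed $f$, put $C^i=\bigoplus\bar K_x$, summed over the fixed facets $x\subset f$ with $\dim x=i$. The restriction maps, with the incidence signs of the fan, make $C^\bullet$ a complex of $\bar{\mathcal R}$-modules.

As a complex of vector spaces, $C^\bullet$ is a direct sum over the $\sigma$-fixed simple objects $A\in\mathcal A_f$. The summand of $A$ is the cellular complex computing $H_c^*(C_A\cap\mathfrak a_f^w)$. For degenerate $A$ it is acyclic by Lemma 2.3(b). For nondegenerate $A$ it has one-dimensional cohomology, in degree $d_f$. We obtain an exact sequence
$$0\to\bar K_f=C^0\to C^1\to\cdots\to C^{d_f}\to\bar K_f^{\rm nd}\to0.\tag{7.1}$$
The identification of the top cohomology is induced by $j_c^*$ for any one top facet $c$, so it is $\bar{\mathcal R}$-linear.

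The module $\bar K_f^{\rm nd}$ is projective by Corollary 4.4(b). By induction on the type of $f$, the modules $C^i$ with $i>0$ are projective. So (7.1) splits and $\bar K_f$ is projective. The same induction shows that
$$(\mathrm{Wh}_xj_x^*)_x:\ \bar K_f\longrightarrow\bigoplus_{x\subset f\text{ fixed}}\bar{\mathcal R}$$
is split injective. Reduction modulo $\mathcal I$ gives an embedding
$$Y_f\hookrightarrow\bigoplus_x\mathbb C[\Gamma].\tag{7.2}$$
In particular $Y_f$ is finite-dimensional.

Corollary 4.4(b) also identifies $\bar K_f^{\rm nd}/\mathcal I\bar K_f^{\rm nd}$ with $\mathfrak M_f$. The split sequence (7.1) stays exact modulo $\mathcal I$. Measuring all dimensions in $\mathfrak a_W$, we get
$$[\mathfrak M_f]=\sum_{x\subset f\text{ fixed}}(-1)^{d-\dim x}[Y_x].$$
Intervals in the poset of fixed facets are Boolean, so Möbius inversion gives
$$[Y_W]=\sum_{x\text{ fixed}}(-1)^{d-\dim x}[\mathfrak M_x].\tag{7.3}$$

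### The equality $V_w=Y_W$

Let $B$ be pure of weight $0$. Lemmas 2.2 and 4.1(c), with (4.2), give
$$\chi\bigl([\mathcal F]\,j_{x!}\omega_x,\ B\bigr)=(t_{\mathcal F},\varphi_{j_x^*B}).$$
By (6.2), this formula determines $\chi$. It shows that $\mathcal I\bar K_W$ lies in the kernel of the pairing. It also shows that the rank of the pairing is the dimension of the span of the tuples $(\varphi_{j_x^*B})_x$. By (7.2), that dimension is $\dim Y_W$. Hence $V_w=Y_W$.

### Identification of $\tilde\rho_{x,\theta}$

Let $x=W_Jy$ be fixed, and put $\tilde L=L_JH$. The maximal torus $TH\subset\tilde L$ acts on the base point of the $y$-th copy of $X$ through the homomorphism
$$\mu:TH\to H,\qquad\mu(t,h)=y^{-1}(t)h.$$
This map is Frobenius-equivariant for the form $\tilde T_x$ of $TH$ of type $ywy^{-1}$. Put $\tilde\theta=\theta\circ\mu$. We show that $\tilde\rho_{x,\theta}$ lies in the Lusztig series of $(\tilde T_x,\tilde\theta)$.

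Let $(T',\theta')$ be a pair for $\tilde L$ that is not geometrically conjugate to $(\tilde T_x,\tilde\theta)$. Let $\mathcal K\in D(\tilde L)$ be the parabolic induction of the Kummer sheaf $\mathcal L_{\theta'}^{-1}$. Its trace function is $\pm\overline{R_{T'}^{\tilde L}(\theta')}$, by Lusztig [Lu] and, for all $q$, Shoji [Sh]. Put $\mathcal N=\mathcal L_\theta^{-1}*\Omega_x$.

The stalk of $(\mathcal K*\mathcal N)_y$ at $p\in P_J/U$ is obtained by integrating, over the Borel subgroups $Q$ of $\tilde L$, the complexes
$$\int_{b\in Q}\mathcal L_{\theta'}^{-1}(b)\otimes\mathcal N_y(b^{-1}p).$$
Choose a maximal torus common to $Q$ and to the Borel subgroup under $p$. Under left translation by this torus, the integrand is equivariant for the ratio of conjugates of $\mathcal L_{\tilde\theta}$ and $\mathcal L_{\theta'}$. This ratio is a nontrivial Kummer sheaf, so the integral vanishes. The same holds for each $y\in x$, and thus $\mathcal K*\mathcal N=0$.

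Apply $\mathrm{Wh}_x$ and Proposition 4.2. We get $t_{\mathcal K}\varepsilon_\theta=0$, so $\tilde\rho_{x,\theta}$ is orthogonal to $R_{T'}^{\tilde L}(\theta')$. Every irreducible character occurs in some Deligne–Lusztig character, so $\tilde\rho_{x,\theta}$ lies in the claimed series.

For a group with connected centre, each series contains exactly one generic character. It occurs with multiplicity one in each signed Deligne–Lusztig character of the series [DL, 10.7]. Hence $\tilde\rho_{x,\theta}$ is the generic part of $(-1)^{\ell(w)}R^{\tilde L}_{\tilde T_x}(\tilde\theta)$.

Restriction to $L_J(\mathbb F_q)$ commutes with Deligne–Lusztig induction. By Clifford theory it also commutes with taking generic parts. So $\tilde\rho_{x,\theta}$ restricts to $\rho_{x,\theta}$, and $\mathfrak M_xe_\theta$ restricts to $\operatorname{Ind}_{P_J(\mathbb F_q)}^{G(\mathbb F_q)}\rho_{x,\theta}$. Theorem B now follows from (7.3). ∎

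**Proof of Corollary C.** If $w$ is elliptic, the only fixed facet is $W$. This gives (a).

For general $w$, the terms with $x\ne W$ are induced from proper parabolic subgroups. So the cuspidal part of $V_{w,\theta}$ is that of $(-1)^d\rho_{W,\theta}$, which is generic. Conversely, every generic irreducible character occurs in some $\rho_{W,\theta}$. The only generic unipotent character is the Steinberg character, which is not cuspidal. This gives (b). ∎

**Remarks.**

1. Convolution with $\mathcal L_\theta^{-1}$ produces monodromic objects and acts on $V_w$ as a nonzero multiple of $e_\theta$. The same holds in the second variable of the pairing. So $V_{w,\theta}$ is also the monodromic representation defined in [MF, §8], and Theorem B computes the character asked for there.

2. If $\theta$ is nonsingular, each signed Deligne–Lusztig character above equals its generic part. Since $\sum_x(-1)^{d-\dim x}=1$, Theorem B reduces to $[V_{w,\theta}]=(-1)^{\ell(w)}R^G_{T(w)}(\theta)$, in agreement with [BP].
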